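\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rk}{rank}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
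\newcommand{\hX}{\hat X}

\begin{document}

\title[Koszul domains and regularity]{The Koszul property implies the Eisenbud--Goto inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eisenbud and Goto conjectured that the regularity of the coordinate ring of a nondegenerate projective variety is at most its degree minus its codimension. McCullough and Peeva showed that no polynomial in the degree is an upper bound. We prove that in characteristic zero the conjectured inequality holds whenever the coordinate ring is Koszul. There is no hypothesis on the dimension, the depth or the singularities.

Along the way we show that a Koszul variety of codimension $h$ in a rational normal scroll, whose rulings cut out an irreducible pencil, has a coordinate ring of regularity at most $h+1$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\KK$ be an algebraically closed field of characteristic zero. Let $S=\Sym V$ be a standard graded polynomial ring over $\KK$, and let $R=S/I$, where $I$ is a homogeneous prime containing no linear forms. Write $X$ for the projective variety of $I$, and $m$, $c$, $e$ for its dimension, codimension and degree. Thus $\dim V=m+c+1$.

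Sadofsky and Shelton \cite{SS} consider an algebra attached to a pure regular cell complex that is connected through codimension one faces. They show that its Koszul property amounts to the vanishing of homology and local homology below the top dimension, and so restricts the singularities of the complex. Here we ask how far the Koszul property restricts the singularity at the vertex of the cone over $X$. The standard measure of the local cohomology at that point is the regularity.

\begin{definition}
Let $P$ be a standard graded $\KK$-algebra and $M$ a finitely generated graded $P$-module.
\begin{enumerate}
\item The \emph{regularity} $\reg_PM$ is the supremum of $j-i$ over the pairs with $\Tor_i^P(M,\KK)_j\ne0$. We abbreviate $\reg_S$ to $\reg$.
\item $P$ is \emph{Koszul} if $\reg_P\KK=0$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
If $R$ is Koszul, then
\[
\reg R\le e-c .
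\]
Equivalently, $H^i_\mm(R)_j=0$ for $i+j>e-c$, where $\mm=R_{\ge1}$.
\end{theorem}

Eisenbud and Goto \cite{EG} conjectured this inequality for every such prime $I$. It holds when $R$ is Cohen--Macaulay or $e=c+1$ \cite{EG}, for curves \cite{GLP}, and for smooth surfaces \cite{La}. In general it fails by more than any polynomial in $e$ \cite{MP}, although some function of $e$ is an upper bound \cite{CCMPV}. For Koszul algebras, Avramov, Conca and Iyengar \cite{ACI} bound the regularity by the projective dimension, and the Betti tables are known when there are at most four equations (see \cite{MM}). We have not found in the literature a bound for Koszul domains that is polynomial in $e$. Theorem~\ref{main} is an equality for nonlinear varieties of minimal degree and for elliptic normal curves of degree at least four.

For toric rings the hypothesis is topological. By \cite{PRS}, the ring of a homogeneous affine semigroup is Koszul exactly when the intervals of its divisibility poset are Cohen--Macaulay over $\KK$. This is the condition on homology and local homology that appears in \cite{SS}. (See \cite{CH} for recent regularity bounds for toric varieties.)

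\begin{corollary}
If all intervals of a homogeneous affine semigroup are Cohen--Macaulay over $\KK$, then its semigroup ring satisfies the Eisenbud--Goto inequality.
\end{corollary}

As in \cite{SS}, purity alone is not enough.

\begin{example}
The ring $\KK[x,y,z,w]/(xz,xw,yz,yw)$ of two skew lines is Koszul, reduced and equidimensional. It has regularity $1$, while $e-c=0$.
\end{example}

We do not treat reducible schemes connected in codimension one, or positive characteristic.

The algebraic half of the proof rests on one observation. Over a Koszul algebra the inclusions $\mm^{s+1}\subseteq\mm^s$ vanish on $\Tor^R(-,\KK)$, so the regularity is bounded by the number of steps needed to build the Koszul complex from vector spaces. Counting steps in this way follows rational Lusternik--Schnirelmann category \cite{FH} and the levels of \cite{ABIM}. We produce the steps from Roberts' Cohen--Macaulay complexes \cite{Ro}. The geometric half finds a suitable pencil on $X$ when $e<2c$. It uses Bogomolov instability in the manner of Reider \cite{Re} (compare Serrano's extension theorem \cite{Se}), and the auxiliary line bundles of \cite{GLP}.

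\section{Powers of the maximal ideal and regularity}

From now on $R$ is Koszul. Complexes are indexed homologically and carry an internal grading. A class of homological degree $i$ and internal degree $j$ lies in \emph{strand} $j-i$. All tensor products are derived. For an $R$-module $M$, let $\Kos(M)=M\otimes\bigwedge V$ be the Koszul complex. It is a complex of $R$-modules with homology $\Tor^S(M,\KK)$.

For a complex $F$ of graded $R$-modules put $\Phi_s(F)=H_*(\mm^s\otimes_RF)$.

\begin{definition}
$F$ has \emph{type $(r,h)$} if for every $s\ge0$ the map $\Phi_{s+h}(F)\to\Phi_s(F)$ is zero in all strands greater than $s+h+r$. We call $F$ \emph{trivial} if it is quasi-isomorphic to a complex annihilated by $\mm$.
\end{definition}

A type passes to direct sums and summands, and remains valid if $r$ or $h$ is increased.

\begin{lemma}\label{type}
\begin{enumerate}
\item A bounded complex with homology in strands $\le r$ has type $(r,0)$.
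\item A trivial complex has type $(r,1)$ for every $r$.
\item If $F$ has type $(r,h)$, then $F[-1]$ has type $(r+1,h)$. If $F'\to F\to F''$ is a triangle whose ends have types $(r,h')$ and $(r,h'')$, then $F$ has type $(r,h'+h'')$.
\item Let $P\to R$ be a graded surjection with $P$ Koszul. If $R\otimes_P\KK$ has type $(r,h)$ with $r\ge0$, then $\reg_PR\le r+h$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $R/\mm^s$ is built from copies of $\KK(-j)$ with $j<s$, so it has regularity less than $s$ over both $R$ and $P$. Hence $\Tor^R(\mm^s,\KK)$ lies in strand $s$. This gives (1) and (2).

The first part of (3) is clear. For the second, take a class of $\Phi_{s+h'+h''}(F)$ in a strand greater than $s+h'+h''+r$. Its image in $\Phi_{s+h'}(F)$ comes from $\Phi_{s+h'}(F')$, and therefore vanishes in $\Phi_s(F)$.

For (4), the map $\Tor^P(\mm^h,\KK)\to\Tor^P(R,\KK)$ is onto in strands $\ge h$, because $\reg_PR/\mm^h<h$. By hypothesis it is zero in strands $>r+h$.
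\end{proof}

We can now give the proof of the theorem, using three results from the next two sections.

\begin{proof}[Proof of Theorem~\ref{main}]
By Corollary~\ref{cyclic}, $\Kos(R)$ has type $(0,c)$. So $\reg R\le c$, which suffices when $e\ge2c$. This includes $m=0$, and the case $m=1$ is in \cite{GLP}. The substance of the theorem is the case $m\ge2$, $e<2c$. Let $q$ be the irregularity of a resolution of $X$. We apply Proposition~\ref{regular} if $q=0$ and Proposition~\ref{irregular} if $q>0$.
\end{proof}

\section{Preliminary homological results}

Sheaves of commutative dg algebras, their modules and their maps are taken up to homotopy, that is, in the derived $\infty$-category of graded quasi-coherent sheaves. A complex has \emph{amplitude $\le h$} over a ring if its tensor product with every module has no homology in degrees above $h$.

\begin{lemma}\label{factor}
Let $\cS$ be the symmetric algebra of a vector bundle on a smooth variety. Let $\cA$ be a graded quotient algebra of $\cS$ with a graded algebra map $R\to\Gamma(\cA)$, and let $\Theta$ be a commutative dg $\cA$-algebra. Suppose that
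\begin{enumerate}
\item $\RR\Gamma(\Theta)$ is concentrated in homological and internal degree $0$;
\item as a map of $\cA$-modules, $\cA\to\Theta$ factors through a complex $\cB$ of amplitude $\le h$ over $\cS$.
\end{enumerate}
Then $F=\RR\Gamma(\cA\otimes_\cS\Theta)$, with $R$ acting on the left factor, has type $(0,h)$.
\end{lemma}

\begin{proof}
The dg algebra $\mathcal D=\cA\otimes_\cS\cA$ has $H_0=\cA$, so the fiber of $\mathcal D\to\cA$ is $\mathcal J=\tau_{\ge1}\mathcal D$. Let $\cN=\cA\otimes_\cS\cB$. The map of $\mathcal D$-modules $\mathcal J\to\mathcal D\to\cN$ factors through $\tau_{\ge1}\cN$. This truncation is built from shifts of $H_1(\cN),\dots,H_h(\cN)$, and $\mathcal D$ acts on each of these through $\cA$.

Apply $-\otimes_\cA\Theta$ on the right factor. By (2), the map $\cA\otimes_\cS\Theta\to\cN\otimes_\cA\Theta$ has a retraction which is linear over the left copy of $\cA$. Hence the first map of the triangle
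\[
\RR\Gamma(\mathcal J\otimes_\cA\Theta)\to F\to\RR\Gamma(\Theta)
\]
factors through a complex $G$ built from the $h$ pieces $\RR\Gamma(H_i(\cN)[i]\otimes_\cA\Theta)$. On each piece $R$ acts through $\RR\Gamma(\Theta)$, so each is trivial by (1).

A class of $\Phi_{s+h}(F)$ in a strand greater than $s+h$ maps to zero in $\Phi_{s+h}(\RR\Gamma(\Theta))$. It therefore comes from $\Phi_{s+h}(G)$, and it vanishes in $\Phi_s(F)$ by Lemma~\ref{type}.
\end{proof}

The complexes $\cB$ are supplied by the following form of the construction in \cite{Ro}.

\begin{lemma}\label{roberts}
Let $\pi:W\to Z$ be a projective morphism of smooth varieties, $\cE$ a vector bundle on $Z$, and $\OO(H)$ a line bundle quotient of $\pi^*\cE$. Suppose $W\to\PP(\cE)$ is birational onto a subvariety of codimension $h$. Then $\cB=\bigoplus_{j\ge0}\RR\pi_*\OO(jH)$ has amplitude $\le h$ over $\Sym\cE$.
\end{lemma}

\begin{proof}
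Let $L=\Spec_W\bigoplus_{j\ge0}\OO(jH)$. The map $\rho:L\to\Spec_Z\Sym\cE$ is proper and birational onto a subvariety of codimension $h$, and $\cB=\RR\rho_*\OO_L$. By Grothendieck duality, the dual of $\cB$ is locally $\RR\rho_*\omega_L[-h]$. By Grauert--Riemenschneider vanishing, $\RR\rho_*\omega_L$ is a sheaf. Dualizing a local free resolution of this sheaf represents $\cB$ by free modules in degrees $\le h$.
\end{proof}

\begin{corollary}\label{cyclic}
If $Q$ is a nonzero graded quotient of $R$ and $\dim_\KK Q_1-\dim Q\le h$, then $\Kos(Q)$ has type $(0,h)$.
\end{corollary}

\begin{proof}
Work over a point, with $\cS=\Sym Q_1$, $\cA=Q$ and $\Theta=\KK$. If $\dim Q=0$, take $\cB=\KK$. Otherwise apply Lemma~\ref{roberts} to a resolution $W$ of a reduced component of $\operatorname{Proj}Q$ of largest dimension. The augmentation factors as $Q\to\cB\to\RR\Gamma(\OO_W)\to\KK$. So $Q\otimes_\cS\KK$ has type $(0,h)$. Finally, $\Kos(Q)$ is the tensor product of this complex with an exterior algebra in strand $0$.
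\end{proof}

The next result replaces the codimension of $X$ in projective space by its codimension in a scroll.

\begin{proposition}\label{pencil}
Let $\lambda\in\KK(X)$ be nonconstant. Put $\ell=\dim\{v\in V:\lambda v\in V\}$ and $h=c+1-\ell$.
\begin{enumerate}
\item $\reg R\le2h+1$.
\item If $\KK(\lambda)$ is algebraically closed in $\KK(X)$, then $\reg R\le h+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a resolution $W\to X$ on which $\lambda$ is a morphism $\pi:W\to\PP^1$, and let $H$ be the pullback of the hyperplane class. Let $M$ and $\cE$ be the kernel and image of $V\otimes\OO\to\pi_*\OO(H)$. We have $H^0(M)=0$ and $h^0(M(1))=\ell$. So $M=M'\oplus M''$, where $M'=\OO(-1)^\ell$ and the summands of $M''$ have degree $\le-2$. Put
\[
\cS=\Sym\bigl((V\otimes\OO)/M'\bigr),\qquad \cA=\cS/I\cS,\qquad \cB=\bigoplus_{j\ge0}\RR\pi_*\OO(jH).
\]
Then $\cB$ is a complex of $\cA$-modules, of amplitude $\le h$ over $\cS$ by Lemma~\ref{roberts}.

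Let $P=\Gamma(\cS)=\RR\Gamma(\cS)$, the ring of the scroll. The Koszul resolution of $\cS$ over $S\otimes\OO$ gives $\Tor^S_0(P,\KK)=\KK$, and for $i\ge1$ it gives $\Tor_i^S(P,\KK)=H^1(\bigwedge^{i+1}M')$, in degree $i+1$. So $P$ is a quotient of $S$ with $\reg P\le1$, and is therefore Koszul \cite{CDR}. The map $\cS\to\cB$ induces a surjection $P\to R$ which kills $\Gamma(I\cS)$, so $\Gamma(I\cS)=IP$. Since $I\cS$ is globally generated, its $H^1$ vanishes. Thus
\[
\RR\Gamma(\cA)=R.
\]

(1) Let $U\subset\PP^1$ be an affine open set. Over $U$ the complex $\RR\pi_*\OO$ is the sum of its homology sheaves, so the trace splits $\OO\to\RR\pi_*\OO$. Lemma~\ref{factor} therefore applies with $\Theta=\OO_U$. As in Corollary~\ref{cyclic}, $\Kos(\cA(U))$ has type $(0,h)$. The Mayer--Vietoris triangle for two such sets covering $\PP^1$ shows that $\Kos(R)$ has type $(1,2h)$.

(2) Put $\Theta=\cS\otimes_P\KK$. Then $\RR\Gamma(\Theta)=\KK$ and $\RR\Gamma(\cA\otimes_\cS\Theta)=R\otimes_P\KK$. We will construct an $\cS$-algebra map $\cA\to\Theta$ which factors $\cA$-linearly through $\cB$. Lemmas~\ref{factor} and \ref{type} then give $\reg_PR\le h$, and the change of rings spectral sequence gives $\reg R\le\reg_PR+\reg P\le h+1$.

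Each fiber of $\cS$ is a quotient of $S$ by linear forms. It has a linear resolution over $P$, because $\reg_P\le\reg_S$ for modules over a Koszul quotient of $S$ \cite{AE}. Hence the part $\Theta_j$ of internal degree $j$ is a vector bundle in homological degree $j$. Since coherent sheaves on $\PP^1$ have no Ext groups above the first,
\begin{equation}\label{vanish}
\Hom(\cG,\Theta_j)=0\quad\text{if $\cG$ is perfect with homology in degrees $\le j-2$.}
\end{equation}

We first map $\Sym\cE$ to $\Theta$. Since $M''$ is a subbundle of $V\otimes\OO$, the map $\Sym M''\to\cS$ factors through $P\otimes\OO$, compatibly with augmentations. This gives a map of $\cS$-algebras
\[
\Sym\cE=\cS\otimes_{\Sym M''}\OO\longrightarrow\cS\otimes_{P\otimes\OO}\OO=\Theta .
\]

Next we extend it to $\cA'=\Sym\cE/I\Sym\cE$, a quotient of $\cA$ which still acts on $\cB$. We build $\cA'$ from $\cC^1=\Sym\cE$ one internal degree at a time. Suppose $j\ge2$ and $\cC^{j-1}\to\cA'$ is an equivalence in internal degrees below $j$. Let $\cG_j$ be the fiber of $\cC^{j-1}_j\to\cA'_j$, and put $\cC^j=\cC^{j-1}\otimes_{\Sym\cG_j}\OO$. The colimit of the $\cC^j$ is $\cA'$.

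We claim by induction that $\cG_j$ has amplitude $\le j-2$ over $\OO$. The complex $\cC^{j-1}_j$ is built from summands of tensor products of at least two factors, chosen from $\cE$ and the earlier $\cG_i[1]$. Each factor has amplitude less than its internal degree, so $\cC^{j-1}_j$ has amplitude $\le j-2$. The sheaf $\cA'_j$ has amplitude $\le1$, and the claim follows. By \eqref{vanish}, any algebra map $\cC^{j-1}\to\Theta$ extends to $\cC^j$. We obtain $\cA'\to\Theta$.

Finally we extend $\cA'\to\Theta$ to an $\cA'$-linear map on $\cB$. Let $\cN$ be the cone of $\cA'\to\cB$. Then $\cN_j$ has homology in degrees $\le j-1$. For $j=0$ this holds because $\pi_*\OO=\OO$, by the hypothesis on $\lambda$. For $j=1$ it holds because $\cE\to\pi_*\OO(H)$ is injective. For $j\ge2$ it is automatic.

Filtering by the internal degree of generators, we build $\cN$ from the free modules on the complexes $(\cN\otimes_{\cA'}\OO)_j$. By the bar construction, the $j$th of these is built from the products
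\[
\cN_{j_0}\otimes\cA'_{j_1}[1]\otimes\dots\otimes\cA'_{j_p}[1],\qquad j_0+\dots+j_p=j,\quad j_1,\dots,j_p\ge1.
\]
Each $\cA'_i[1]$ has amplitude $\le i$, since $\cA'_1=\cE$ is locally free. So $(\cN\otimes_{\cA'}\OO)_j$ has homology in degrees $\le j-1$. The successive obstructions lie in $\Hom((\cN\otimes_{\cA'}\OO)_j[-1],\Theta_j)$, and they vanish by \eqref{vanish}.
\end{proof}

\section{Varieties of small degree}

Throughout this section $m\ge2$ and $e<2c$. Let $\hX\to X$ be a resolution and $H$ the pullback of the hyperplane class. Choose general $a_1,\dots,a_{m-1}\in V$, and write $(a)$ for the ideal they generate. The first $m-2$ of them cut out a smooth irreducible surface $\Sigma\subseteq\hX$. All of them cut out a smooth irreducible curve $C\subset\Sigma$, of genus $g$.

We have $h^0(C,H)\ge c+2>e/2+1$, so $H|_C$ is nonspecial by Clifford's theorem. Put
\[
\varepsilon=h^0(C,H)-(c+2)\ge0,\qquad \nu=-K_\Sigma\cdot H=e-2g+2 .
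\]
Riemann--Roch gives
\begin{equation}\label{numbers}
e-c=g+\varepsilon+1,\qquad \nu=2\varepsilon+4+(2c-e)\ge2\varepsilon+5,\qquad g\le c-2.
\end{equation}

Since $\nu>0$, the surface $\Sigma$ is birationally ruled. Kawamata--Viehweg vanishing gives $q=h^1(\OO_{\hX})=h^1(\OO_\Sigma)$. If $q=0$, let $\pi:\hX\to T$ be the map to a point. If $q>0$, the Albanese image of $\hX$ is a curve, because the general section $\Sigma$ cannot have two-dimensional image in an abelian variety. Let $\pi:\hX\to T$ be the Stein factorization. By Bertini, $\pi|_\Sigma$ has connected fibers. So it is the ruling of $\Sigma$, and $T$ has genus $q$. In this case $k$ denotes the $H$-degree of its fibers.

\subsection{The linear sections control the section modules.}

For an effective divisor $A$ on $T$ (zero if $q=0$), put
\[
B_A=\bigoplus_{j\ge0}\RR\Gamma(\hX,jH+\pi^*A),\qquad \Gamma_A=\bigoplus_{j\ge0}H^0(C,jH+\pi^*A).
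\]
The ring $\bar R=H_0(B_0)$ is the normalization of $R$. We call a module \emph{small} if it has regularity $\le2$, generators in degrees $\le1$, and relations in degrees $\le2$.

\begin{lemma}\label{sections}
The module $\Gamma_A$ is small. The complex $B_A\otimes_SS/(a)$ agrees with $\Gamma_A$ in positive internal degrees, and is $\RR\Gamma(T,A)$ in degree $0$. If $H^1(T,A)=0$, then $B_A$ is a small module on which $a_1,\dots,a_{m-1}$ is a regular sequence.
\end{lemma}

\begin{proof}
Since $H|_C$ is nonspecial, $\reg\Gamma_A\le2$. The image of $V$ in $H^0(C,H)$ is base point free of dimension $c+2$. For this space, Green's duality theorem makes the Koszul group $K_{p,2}(C,\pi^*A;H)$ dual to $K_{c-p,0}(C,K_C-\pi^*A;H)$. By his vanishing theorem the latter is zero if $h^0(K_C-\pi^*A)\le c-p$ \cite[\S\S2c, 3a]{Gr}. This holds for $p\le1$ by \eqref{numbers}. So $\Gamma_A$ is small over $S/(a)$. The same argument applies to any submodule that agrees with $\Gamma_A$ in positive degrees.

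For $1\le j\le m-2$ we have $\RR\pi_*\OO(K_{\hX}+jH)=0$. The higher direct images vanish by Kawamata--Viehweg. The direct image vanishes because the divisor is negative on a covering family of curves in the fibers, namely the curves $C$ if $q=0$ and the rulings of the surfaces $\Sigma$ if $q>0$. By duality, $\OO(\pi^*A-jH)$ has no cohomology for these $j$.

The Koszul resolution of $\OO_C$ now gives the assertion in positive degrees. That of $\OO_\Sigma$ gives $\RR\Gamma(\hX,\pi^*A)=\RR\Gamma(\Sigma,\pi^*A)=\RR\Gamma(T,A)$. If $H^1(T,A)=0$, then $B_A\otimes_SS/(a)$ is a small module, and the last assertion follows from Nakayama's lemma.
\end{proof}

We also need the outcome of the minimal model program for $\Sigma$.

\begin{lemma}\label{mmp}
There is a sequence of blow-downs $\Sigma\to\Sigma'$, contracting curves of successive $H$-degrees $b_i\ge0$, such that one of the following holds.
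\begin{enumerate}
\item $\Sigma'$ is a $\PP^1$-bundle whose fibers have degree $k\le2e/\nu$, and
\[
\nu\le e/k+2k(1-q).
\]
\item $\Sigma'=\PP^2$, the image of $H$ has degree $d\le3e/\nu$, and all $b_i\le d/3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau>0$ be least such that $K_\Sigma+\tau H$ is pseudo-effective. Then $\nu\le\tau e$. Contract $(-1)$-curves of degree $\le1/\tau$ for as long as possible, pushing $H$ forward. This keeps $H$ nef and does not change $\tau$. Call the result $(\Sigma',H')$.

For $t$ slightly less than $\tau$, the cone theorem gives a $K$-negative extremal ray on which $K_{\Sigma'}+tH'$ is negative. It is not spanned by a $(-1)$-curve. So $\Sigma'$ is a $\PP^1$-bundle with $k\le2/\tau$, or $\PP^2$ with $d\le3/\tau$. Pseudo-effectivity of $K_{\Sigma'}+\tau H'$ forces equality in both cases.

In the bundle case $(K_{\Sigma'}+\tau H')^2=0$ and $K_{\Sigma'}^2=8(1-q)$. Hence $-K_{\Sigma'}\cdot H'=H'^2/k+2k(1-q)$, and
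\[
\nu-e/k=2k(1-q)-\sum b_i(1-b_i/k)\le2k(1-q).\qedhere
\]
\end{proof}

When $q>0$ we are in case (1), and $k$ has its earlier meaning.

\subsection{Pencils of low degree when the irregularity is zero}

Let $\gamma$ be the gonality of $C$.

\begin{lemma}\label{gonality}
Suppose $q=0$ and $\nu\ge9$. Then $e(e-4\gamma)>(\nu-6)^2$, unless $H|_\Sigma$ is the pullback of $\OO(3)$ by a birational morphism $\Sigma\to\PP^2$.
\end{lemma}

\begin{proof}
If $g=0$, the left side is $(\nu-2)(\nu-6)$. So assume $g\ge1$, that is, $e\ge\nu$. If $\gamma\le2e/\nu$, then
\[
e(e-4\gamma)\ge e^2(\nu-8)/\nu\ge\nu(\nu-8)\ge(\nu-6)^2,
\]
with equality throughout only for $e=\nu=9$. This settles case (1) of Lemma~\ref{mmp}. Indeed $\gamma\le k$ there, and $e=\nu=9$ would force $k=2$ and $\nu\le17/2$.

In case (2) let $b$ be the largest $b_i$, or $0$ if there are none. We have $e=d^2-\sum b_i^2$ and $\nu=3d-\sum b_i$, so $d\ge3$. Projection from a point gives $\gamma\le d-\max(b,1)$.

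Suppose $d\ge6$, so that $e\ge2\nu$. If $\nu\le2d$, then $e\ge d^2-b(3d-\nu)$ gives
\[
2e-(d-b)\nu\ge(d-3b)(2d-\nu)\ge0,
\]
and again $\gamma\le2e/\nu$. If $\nu>2d$, then $\nu\ge13$ and $e-4\gamma\ge d(\nu-12)/3+4\ge2\nu-20$. This suffices, since $2\nu(2\nu-20)>(\nu-6)^2$.

Suppose $d\le5$. Then $b\le1$, so $e=d^2-3d+\nu$. For $d=5$ the left side is at least $(\nu+10)(\nu-6)$, and for $d=4$ it is at least $(\nu+4)(\nu-8)$. Both exceed $(\nu-6)^2$. For $d=3$ all $b_i$ vanish, which is the stated exception.
\end{proof}

\begin{lemma}\label{extend}
If $e>4\gamma$, then there is a nonconstant $\psi\in\KK(X)$ whose general fiber has degree $f$ satisfying $e-2f\ge\sqrt{e(e-4\gamma)}$.
\end{lemma}

\begin{proof}
Let $\varphi:C\to\PP^1$ have degree $\gamma$, given by sections $u_1,u_2$ generating a line bundle $L$. The blow-up $X'$ of $\hX$ along $C$ maps to $\PP^{m-2}$. Its fibers $\Sigma_t$ are the linear sections through $C$, and its exceptional divisor is $C\times\PP^{m-2}$. (For $m=2$ we have $X'=\Sigma$.)

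On the geometric generic fiber, let $E=\ker(\OO^2\to L)$. This bundle has $c_1=-H$ and $c_2=\gamma$, so $c_1^2>4c_2$. Bogomolov's theorem (see \cite{Re}) gives a saturated subsheaf $\OO(-D)\subset E$ with
\[
(H-2D)^2\ge e-4\gamma,\qquad (H-2D)\cdot H>0.
\]
Put $f'=H\cdot D<e/2$. The Hodge index theorem gives $(e-2f')^2\ge e(e-4\gamma)$.

The two sections of $\OO(D)$ defining $\OO(-D)\to\OO^2$ do not both vanish on $C$, because $f'<e$. Their ratio $\psi$, with a suitable sign, therefore restricts to $\varphi$. In particular $f'>0$. We then have $f'-\gamma\le D^2\le f'^2/e<f'/2$, so $f'<2\gamma$.

The subsheaf is unique. Two independent ones would make $D_1+D_2-H$ effective, although it has negative degree. So $\psi$ is defined over $\KK(\PP^{m-2})$, which means that $\psi\in\KK(X)$.

Write $\psi=s_1/s_2$ with sections on $\hX$ having no common divisor. Let $r$ be their least order of vanishing along $C$. Removing $r$ times the exceptional divisor gives sections $s_1',s_2'$ on $X'$ with no common divisor. Their degree $f$ on the generic fiber is at most $f'$. It remains to show $r=0$, for then $f$ is the degree of a general fiber of $\psi$ on $X$.

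If $m=2$ this is clear, so let $m\ge3$. On $C\times\PP^{m-2}$ we have $s_i'=u_iw$, where $w$ is a nonzero section of $N\boxtimes\OO(r)$ and $\deg N=f-\gamma<\gamma$. Since $\gamma$ is the gonality, $h^0(N)=1$. So $w=w_1\boxtimes w_2$, with $w_2$ a form of degree $r$.

Suppose $r>0$, and let $t$ be a general point of a component of $w_2=0$. Then $\Sigma_t$ has pure dimension two. A general combination of $s_1',s_2'$ vanishes on no component of $\Sigma_t$, since these sections have no common divisor. It cuts out on $\Sigma_t$ an effective cycle of degree $f<e$ which contains $C$. This is impossible because $H$ is nef and $H\cdot C=e$.
\end{proof}

\begin{proposition}\label{regular}
If $q=0$, then $\reg R\le e-c$.
\end{proposition}

\begin{proof}
By Lemma~\ref{sections}, $\bar R=B_0$ is small, and $\bar R/R$ has $\varepsilon$ generators of degree one with linear relations. If $\varepsilon\le1$, then $\bar R/R$ is zero or a quotient of $S(-1)$ by linear forms, so $\reg R\le2$. This suffices unless $e=c+1$, where the result is in \cite{EG}.

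Let $\varepsilon\ge2$, so that $\nu\ge9$. The exception in Lemma~\ref{gonality} is treated in the appendix. Otherwise Lemma~\ref{extend} gives $\psi$ with $e-2f>\nu-6$. Since $e\equiv\nu\pmod 2$, we get $e-2f\ge\nu-4$, that is, $f\le g+1$.

Because $q=0$, the algebraic closure of $\KK(\psi)$ in $\KK(X)$ is $\KK(\lambda)$ for some $\lambda$. We use the notation of the proof of Proposition~\ref{pencil} for this $\lambda$. A general fiber is irreducible, of dimension $m-1$ and degree at most $g+1$. Bounding its linear span gives $\rk\cE\le m+g$. Since $H^0(\cE)\subseteq\bar R_1$, we also have
\[
\rk M''\le h^1(M)=h^0(\cE)-\dim V\le\varepsilon .
\]
Hence $h=\rk\cE+\rk M''-m\le g+\varepsilon$. Proposition~\ref{pencil}(2) and \eqref{numbers} finish the proof.
\end{proof}

\subsection{The implications of positive irregularity}

The rational functions we now use come from $T$ and have disconnected fibers. So only the weaker part of Proposition~\ref{pencil} applies. We first deal with a boundary case.

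\begin{lemma}\label{elliptic}
If $q=1$ and $\varepsilon\le1$, then $\reg R\le5$.
\end{lemma}

\begin{proof}
By Lemma~\ref{sections}, $B_0\otimes_SS/(a)$ has $H_0=\Gamma_0$, $H_{-1}=\KK$, and no other homology. So $\Tor^S(B_0,\KK)$ lies in strands $\le2$, with $\Tor_0$ in degrees $\le1$. By Nakayama's lemma there is a triangle $\bar R\to B_0\to N[-1]$, where $N$ is a module with $N/(a)N=\KK$. Since $\Tor_0^S(B_0,\KK)$ maps onto $\Tor_1^S(N,\KK)$, the module $N$ is a quotient of $S$ by linear forms. It follows that $\reg\bar R\le2$.

We show that $\bar R/R$ is cyclic. There is an exact sequence
\[
\Tor_2^S(N,S/(a))\to\bar R/(a)\bar R\to\Gamma_0\to\Tor_1^S(N,S/(a))\to0,
\]
and $\Tor^S(N,S/(a))$ is the exterior algebra on a vector space in degree one. Let $G$ be the cokernel of $R\to\Gamma_0$. It has $\varepsilon\le1$ generators and linear relations. It has dimension at most one, because $C$ maps birationally to its image. So every submodule of $G$ is cyclic. Since $G$ maps onto the $\Tor_1$ term, that term has dimension at most one, and the $\Tor_2$ term vanishes. Thus $\bar R/(R+(a)\bar R)$ embeds in $G$, and $\bar R/R$ is cyclic.

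Let $\mathfrak c$ be the conductor. Then $\bar R/R$ is free over $R/\mathfrak c$, so it is a direct summand of $\bar R/\mathfrak c$ as an $R$-module. In $\Kos(\bar R)$, the strands $\ge3$ together with a complement to the cycles in strand $2$ form an acyclic subcomplex of $\bar R$-modules. Filtering the quotient by strands builds $\Kos(\bar R)$ from three complexes annihilated by $\bar R_{\ge1}$. So $\Kos(\bar R/\mathfrak c)=\Kos(\bar R)\otimes_{\bar R}\bar R/\mathfrak c$ is built from three trivial complexes. By Lemma~\ref{type}, $\Kos(R)$ has type $(2,3)$.
\end{proof}

\begin{proposition}\label{irregular}
If $q>0$, then $\reg R\le e-c$.
\end{proposition}

\begin{proof}
Let $A_0$ be a general effective divisor of degree $q$ on $T$, let $p$ be a general point, and put $A_j=A_0+jp$. These divisors are nonspecial, with $h^0(A_j)=j+1$. Viewing their sections as rational functions, put
\[
R^j=R\cdot H^0(T,A_j)\subseteq B_{A_j},\qquad \mu_j=\dim(B_{A_j}/R^j)_1,\qquad Q^j=R^{j+1}/R^j.
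\]
Then $R^0=R$. Lemma~\ref{sections} gives
\[
\dim(B_{A_j})_1=e+k(q+j)+1-g+(m-1)(j+1).
\]
So $\mu_0=\varepsilon+kq$ and $\dim Q^j_1=m+h_j$, where
\[
h_j=k-1+\mu_j-\mu_{j+1}.
\]
The module $Q^j$ is generated by a function with a pole of order $j+1$ at $p$. Its annihilator vanishes on the image of $\pi^{-1}(p)$, so $\dim Q^j\ge m$. By Corollary~\ref{cyclic}, $\Kos(Q^j)$ has type $(0,h_j)$.

Suppose $k=1$. Then $g=q$, and the general fibers of $\pi$ map to linear spaces. Let $M$ and $\cE$ be the kernel and image of $V\otimes\OO_T\to\pi_*\OO(H)$. The map $\hX\to\PP(\cE)$ is birational, so $B_{A_j}=\RR\Gamma(T,\Sym\cE\otimes\OO(A_j))$. For large $j$ all the groups $H^1(\bigwedge^iM\otimes\OO(A_j))$ vanish. Then $B_{A_j}$ has regularity $0$, so it equals $R^j$ and $\mu_j=0$. Thus $\Kos(R^j/R)$ has type $(0,h_0+\dots+h_{j-1})=(0,\mu_0)$, and $\Kos(R)$ has type $(1,\mu_0)$. This gives $\reg R\le\varepsilon+g+1=e-c$.

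Suppose $k\ge2$. Lemma~\ref{mmp} gives
\begin{equation}\label{ruled}
e\ge k\nu+2k^2(q-1).
\end{equation}
Put $u=\varepsilon+k(q-1)$. If $u\le1$, then Lemma~\ref{elliptic} applies. It suffices, because $e\ge2\nu\ge8+2(2c-e)$ gives $2(e-c)=e-(2c-e)>8$.

So let $u\ge2$. From \eqref{numbers}, \eqref{ruled} and $2g-2=e-\nu$ we get
\[
g\ge(k-1)u+k(q-1)+\tfrac12(5k-3).
\]
Consequently
\begin{align}
g-k(q+1)&\ge(k-1)u+\tfrac12(k-3)>0,\label{first}\\
g-\bigl(\varepsilon+2k(q+1)-6\bigr)&\ge(k-2)\bigl(u-\tfrac32\bigr)+\tfrac32>0.\label{second}
\end{align}

If $\mu_1\le1$, then $B_{A_1}/R^1$ is zero or a quotient of $S(-1)$ by linear forms, since $B_{A_1}$ is small. So $\reg R^1\le2$, and $\Kos(R)$ has type $(2,h_0)$. By \eqref{first},
\[
\reg R\le h_0+2\le\varepsilon+k(q+1)+1\le e-c .
\]

If $\mu_1\ge2$, let $1,\lambda$ be a basis of $H^0(T,A_1)$. Then $Q^0_1=V/\{v:\lambda v\in V\}$, so $h_0$ is the number $h$ of Proposition~\ref{pencil}. By part (1) of that proposition and \eqref{second},
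\[
\reg R\le2h_0+1\le2\varepsilon+2k(q+1)-5\le e-c.\qedhere
\]
\end{proof}

\appendix
\section{Projections of the cubic Veronese surface}

It remains to treat the exception in Lemma~\ref{gonality}, with $\varepsilon\ge2$. Here $e=\nu=9$, so \eqref{numbers} gives $\varepsilon=2$ and $c=5$. We show that $\reg R\le3$, which is less than $e-c$.

The quotient of $\bar R$ by the regular sequence $a_1,\dots,a_{m-2}$ is the third Veronese subring of a polynomial ring in three variables. Isolated quotient singularities of dimension at least three are rigid \cite{Sc}, so $\bar R$ is a graded polynomial extension of that ring. Hence $X$ is a cone over a surface with the same invariants, and we may assume $m=2$.

Now $V$ is the space of ternary cubics orthogonal to a pencil $Z$ of cubics in the dual variables. The pencil contains no cube, because $V$ has no base point. The module $Q=\bar R/R$ has two generators of degree one and linear relations.

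Suppose $\dim Q\le1$. The Buchsbaum--Rim complex of the presentation of $Q$ has generators in strands $\le2$, and its homology has dimension at most one. So $\reg Q\le2$. Since $\bar R$ is small, $\reg R\le3$.

Suppose $\dim Q\ge2$. Then infinitely many secant or tangent lines of the Veronese surface meet the line $\PP(Z)$. A point off the surface lies on at most one such line, because subschemes of length at most four impose independent conditions on cubics. So $\PP(Z)$ lies in the secant variety, and every cubic of $Z$ has a triple point.

If the triple point is fixed, some first-order operator kills $Z$. If it moves, then by Bertini it moves along a fixed line $x=0$. Bertini applied to the residual conics then shows that $x^2$ divides every member of $Z$. In both cases there are independent first-order operators $w_1,w_2$ such that $w_1Z+w_2Z$ has dimension at most two.

Regard $w_1,w_2$ as linear forms on $\PP^2$. The quadrics $y$ orthogonal to $w_1Z+w_2Z$ form a space of dimension at least four, and they satisfy $w_1y,w_2y\in V$. So $\lambda=w_1/w_2$ has $\ell\ge4$, and its general fiber is irreducible. Proposition~\ref{pencil}(2) gives $\reg R\le3$.

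\end{document}
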